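\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Wb}{\overline W}
\newcommand{\En}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\tm}{\mathsf t}
\newcommand{\Mo}{\mathsf M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\title[Order parameter of the chiral Potts model]{Energy function and the order parameter of the chiral Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the formula of Albertini, McCoy, Perk and Tang for the order parameter of the integrable $N$-state chiral Potts model, without any analyticity assumption. It holds in every ergodic Gibbs measure, for all physical rapidities and all temperatures below the critical one. The proof deforms the energy function of the level-1 perfect crystal of type $A_{N-1}^{(1)}$ into a conserved operator with integer spectrum.
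\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In \cite{Yang52}, Yang computed the spontaneous magnetization $(1-\kappa^2)^{1/8}$ of the planar Ising model. Here $\kappa=0$ at zero temperature and $\kappa=1$ at the critical point. The integrable \emph{chiral Potts model} extends the Ising model to spins in $\Z/N\Z$. It grew out of the quantum chains of \cite{HKN83,GR85}, and Baxter, Perk and Au-Yang found its Boltzmann weights for all $N$ in \cite{BPA88}. They depend on $\kappa$ and on two \emph{rapidities}. In \cite{AMPT89}, Albertini, McCoy, Perk and Tang conjectured from series expansions that
\begin{equation}\label{conj}
\langle \omega^{r\sigma}\rangle=(1-\kappa^2)^{r(N-r)/2N^2},\qquad \omega=e^{2\pi i/N},\quad 0<r<N.
\end{equation}
For $N\ge3$ the weights are not functions of a difference of rapidities. Hence the corner transfer matrix method, which connects one-point functions with perfect crystals \cite{KMN1}, is not available.

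Two derivations of \eqref{conj} are known. In \cite{Bax05}, Baxter obtained it by the broken line method of Jimbo, Miwa and Nakayashiki \cite{JMN93}, assuming that certain infinite volume limits exist and have prescribed analytic properties. In \cite{ISTPG10}, Iorgov, Shadura, Tykhyy, Pakuliak and von Gehlen computed spin matrix elements between particular eigenvectors of the \emph{superintegrable} chain and found the limit \eqref{conj}; see also Baxter \cite{Bax09,Bax10} and Au-Yang and Perk \cite{AP11}. For $N\ge 3$, however, the superintegrable weights are not positive, and these eigenvectors need not be ground states \cite{AMP89}. To reach the model with positive weights one appeals to $Z$-invariance \cite{Bax78}, assuming that distant rapidity lines have no effect and that no other phase intervenes. Some of Baxter's formulas for the six-vertex and random cluster models have recently received a rigorous treatment \cite{FK26}. To our knowledge, \eqref{conj} has not been proved for the Gibbs measures of the model for any $N\ge3$.

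We prove that \eqref{conj} holds, up to adding a constant to all spins, in \emph{every} ergodic Gibbs measure, for all $N$, all $0<\kappa<1$ and all physical rapidities (Theorem \ref{main}). In particular, no disordered phase coexists with the ordered ones, and the critical exponents of the order parameters are $r(N-r)/2N^2$.

We use an energy function, as does the construction of reduced Young walls by Fan, Han, Kang and Shin \cite{FHKS22}. They select walls by the vanishing of an integer, the \emph{affine energy}, and this condition persists because the integer is constant on connected components. Our argument has a similar feature, with the interval of temperatures in place of a component of a crystal graph. At $\kappa=0$ the transfer matrix is essentially a power of the spectral parameter, and the exponent is the energy of a Young wall of type $A_{N-1}^{(1)}$. For $\kappa>0$ we define the energy of an eigenvector as the winding number of its eigenvalue. A norm estimate shows that this integer cannot jump while $\kappa<1$. The states of energy zero are therefore quasi-local deformations of the flat walls. This proves $Z$-invariance for them and allows us to compute their magnetization at the superintegrable point. Finally, we show that these states determine the magnetization of every ergodic Gibbs measure.

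Section \ref{S1} recalls the energy function and the model. Section \ref{S2} contains the norm estimate, and Section \ref{S3} constructs the deformed energy operator. In Section \ref{S4} we carry out the superintegrable computation, whose outcome is known from the works cited above. The main theorem is proved in Section \ref{S5}.

\section{Young walls and the chiral Potts model}\label{S1}

The following notation is used throughout.
\begin{itemize}
\item[\textendash] $N\ge2$, $\Z_N=\Z/N\Z$, $\omega=e^{2\pi i/N}$, and $\T$ is the unit circle.
\item[\textendash] $\kappa\in(0,1)$ is the modulus usually written $k'$, and $k=\sqrt{1-\kappa^2}$.
\item[\textendash] $M_r=(1-\kappa^2)^{r(N-r)/2N^2}$ for $0<r<N$.
\item[\textendash] $V=\C^N$ has basis $|a\rangle$ $(a\in\Z_N)$, with $X|a\rangle=|a+1\rangle$ and $Z|a\rangle=\omega^a|a\rangle$.
\item[\textendash] $L$ is the length of a ring with state space $V_1\otimes\cdots\otimes V_L$.
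\item[\textendash] In estimates, $C$ and $c$ are positive constants independent of $L$.
\end{itemize}

\subsection{Energy function}
A Young wall of type $A_{N-1}^{(1)}$ is given by the numbers $Y_0\ge Y_1\ge\cdots$ of blocks added to its columns. It is reduced if $Y_j-Y_{j+1}<N$ for all $j$, and the classes $\sigma_j=Y_j \bmod N$ label the corresponding path \cite{Kang03}. In the principal gradation, the energy function is
\[
H(a,b)=\text{the representative of $a-b$ in }\{0,\dots,N-1\}.
\]
As in \cite{FHKS22}, a wall is reduced exactly when all affine energies $H(\sigma_j,\sigma_{j+1})+Y_{j+1}-Y_j$ vanish. For an $L$-periodic sequence $\sigma$, the \emph{total energy}
\[
A_0(\sigma)=\sum_{j=1}^LH(\sigma_j,\sigma_{j+1})
\]
is the loss of height of the reduced wall over one period. It is a multiple of $N$, and it vanishes only on the constant sequences $\mathbf a=(a,\dots,a)$. We regard $A_0$ as a diagonal operator.

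\subsection{Boltzmann weights}
A \emph{rapidity} is a triple $p=(x_p,y_p,\mu_p)$ with
\[
x_p^N=1-\kappa\lambda_p^{-1},\qquad y_p^N=1-\kappa\lambda_p,\qquad\text{where }\lambda_p=\mu_p^N .
\]
(The usual $x_p,y_p$ have been multiplied by $k^{1/N}$.) The weights are the functions on $\Z_N$ given by
\begin{equation}\label{weights}
\frac{W_{pq}(n)}{W_{pq}(n-1)}=\frac{\mu_p}{\mu_q}\,\frac{y_q-\omega^nx_p}{y_p-\omega^nx_q},\qquad
\frac{\Wb_{pq}(n)}{\Wb_{pq}(n-1)}=\mu_p\mu_q\frac{\omega x_p-\omega^nx_q}{y_q-\omega^ny_p},
\end{equation}
normalized by $W_{pq}(0)=\sum_n\Wb_{pq}(n)=1$. For fixed $p$, the transfer matrix is
\[
\tm(q)(\sigma,\sigma')=\prod_{j=1}^L\Wb_{pq}(\sigma_j-\sigma'_j)\,W_{pq}(\sigma_j-\sigma'_{j+1}).
\]

\begin{Thm}[\cite{BPA88}]
There is a scalar $\rho=\rho(p,q,q')$ such that
\begin{equation}\label{STR}
\sum_d\Wb_{qq'}(b-d)W_{pq'}(a-d)\Wb_{pq}(d-c)=\rho\,W_{pq}(a-b)\Wb_{pq'}(b-c)W_{qq'}(a-c).
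\end{equation}
The matrices $\tm(q)$ commute with each other.
\end{Thm}

For $u\in\mathbb R$, put $\theta=\frac1N\arcsin(k\sin Nu)$ and $u^\pm=u\pm\theta$. Then
\[
x=k^{1/N}e^{iu^-},\qquad y=k^{1/N}e^{i(u^++\pi/N)},\qquad \mu=e^{i\theta}\Big(\frac{\cos N\theta+k\cos Nu}{\kappa}\Big)^{1/N}
\]
is a rapidity. A pair $(p,q)$ of such rapidities is \emph{physical} if $0<u_q-u_p<\pi/N$. The ratios \eqref{weights} are then positive multiples of
\[
\frac{\sin\big(\frac{\pi(2n-1)}{2N}-\frac{u_q^+-u_p^-}2\big)}{\sin\big(\frac{\pi(2n-1)}{2N}+\frac{u_q^--u_p^+}2\big)},\qquad
\frac{\sin\big(\frac{\pi(n-1)}N+\frac{u_q^--u_p^-}2\big)}{\sin\big(\frac{\pi n}N-\frac{u_q^+-u_p^+}2\big)}.
\]
The functions $u^\pm$ have positive derivatives and satisfy $u^\pm(u+\pi/N)=u^\mp(u)+\pi/N$. Hence all weights are positive. They are real-analytic up to $q=p$, where $\tm(p)=1$ and $\partial_{u_q}\Wb_{pq}(n)>0$ for $n\ne0$.

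\begin{defn}
The \emph{model $(p,q)$} has spins $\sigma^n_j\in\Z_N$, $(n,j)\in\Z^2$, and formal weight
\[
\prod_{n,j}\Wb_{pq}(\sigma^n_j-\sigma^{n+1}_j)\,W_{pq}(\sigma^n_j-\sigma^{n+1}_{j+1}).
\]
Its graph is a square lattice drawn diagonally, and $\sigma^n$ is the $n$-th \emph{row}. A Gibbs measure \cite{Geo11} is \emph{ergodic} if it is invariant and ergodic under $\Z^2$.
\end{defn}

The shift $u\mapsto u+\pi/N$ sends $p$ to $p^*=(y_p,\omega x_p,\mu_p^{-1})$. By \eqref{weights}, $W_{qp^*}(n)\propto\Wb_{pq}(n)$ and $\Wb_{qp^*}(n)\propto W_{pq}(-n)$. Thus
\begin{equation}\label{rot}
\text{the model $(q,p^*)$ is the model $(p,q)$ rotated by a right angle.}
\end{equation}
Let $o$ be the rapidity with $u_o=-\pi/2N$. At this point $|\mu|=1$, the numbers $x,y$ are principal $N$-th roots, and $d\log\mu/du=k/\kappa$.

\section{Transfer matrices on the unit circle}\label{S2}

In Sections \ref{S2}--\ref{S4}, $x_p$ and $y_p$ are principal roots, and we identify $p$ with $\mu_p$. Unless stated otherwise $p\in\T$, so that $y_p=\bar x_p$. We fix $\kappa_0\in(0,1)$ and allow $\kappa\in[0,\kappa_0]$. Constants are uniform in $\kappa$ and in the rapidities.

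\subsection{Unitary gates}
Put $U_{2j}=X_j$ and $U_{2j+1}=Z_jZ_{j+1}^{-1}$. Then $U_{i+1}U_i=\omega U_iU_{i+1}$, and other pairs commute. Define the \emph{gate} $R_i(p,q)=w_i(U_i)$, where $w_i(\omega^n)$ is $W_{pq}(n)$ for odd $i$ and $\sum_l\omega^{nl}\Wb_{pq}(l)$ for even $i$. By \eqref{weights} and a Fourier transform,
\begin{equation}\label{ratio}
\begin{gathered}
w_i(1)=1,\qquad \frac{w_i(\omega^n)}{w_i(\omega^{n-1})}=\frac{\alpha-\omega^n\beta}{\gamma-\omega^n\delta},\\
(\alpha,\beta,\gamma,\delta)=\begin{cases}(\mu_py_q,\ \mu_px_p,\ \mu_qy_p,\ \mu_qx_q)& (i\text{ odd}),\\ (y_q,\ \mu_p\mu_qx_p,\ y_p,\ \mu_p\mu_qx_q)&(i\text{ even}).\end{cases}
\end{gathered}
\end{equation}
Note that $\gamma^N-\delta^N$ equals $\kappa(1-\lambda_p\lambda_q)$ for odd $i$ and $1-\lambda_p\lambda_q$ for even $i$.

We have $|\alpha|=|\delta|$, $|\beta|=|\gamma|$ and $\bar\alpha\beta=\bar\gamma\delta$, so the ratios have modulus one. At any point at most one of the $N$ denominators vanishes, and the product of the $N$ ratios is $1$. Hence the gates are unitary and real-analytic on $[0,\kappa_0]\times\T^2$. They satisfy $R_i(p,p)=1$ and
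\begin{equation}\label{zero}
R_{2j}=1,\qquad R_{2j+1}=(\mu_p/\mu_q)^{H(\sigma_j,\sigma_{j+1})}\qquad\text{at }\kappa=0.
\end{equation}
The relation \eqref{STR}, together with its image under negation of all spins, gives
\begin{equation}\label{braid}
R_{i+1}(q,q')R_i(p,q')R_{i+1}(p,q)=\rho^{\pm1}R_i(p,q)R_{i+1}(p,q')R_i(q,q'),
\end{equation}
with the sign $+$ for odd $i$ and $-$ for even $i$.

\subsection{A norm estimate}
For $0<a<N$, define polynomials $h_{ab}(s)$ by
\[
\phi_a(z)=\prod_{l=1}^a\frac{1-\omega^lsz}{1-\omega^lz}=\sum_{b\ge0}h_{ab}(s)z^b .
\]
Partial fractions show that $h_{a,b+N}=h_{ab}$ for $b\ge1$. Also $h_{ab}(1)=0$ for $b\ge1$.

\begin{Lem}\label{orth}
If $\arg s=-\pi/N$ and $0<a,a'<N$, then
\[
\sum_{b=1}^{N-1}h_{ab}(s)\overline{h_{a'b}(s)}\,|s|^{-b}\sin\frac{\pi b}N=\delta_{aa'}(1+|s|^{-N})\,|s|^a\sin\frac{\pi a}N .
\]
\end{Lem}

\begin{proof}
Both sides are Laurent polynomials in $|s|$, so we may assume $|s|>1$, and also $a\ge a'$. Note that $\bar s=\omega s$. For $\zeta\in\{s,\bar s\}$, the sum $I(\zeta)=\sum_{b\ge0}h_{ab}\overline{h_{a'b}}\,\zeta^{-b}$ is the mean value, over a circle $1<|z|<|s|$, of
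\[
\phi_a(z/\zeta)\,\overline{\phi_{a'}(1/\bar z)}=\phi_a(z/\zeta)\,\bar s^{\,a'}\prod_{l=1}^{a'}\frac{1-\omega^{l-1}z/s}{1-\omega^lz}.
\]
If $a=a'$ and $\zeta=\bar s$, this function is $\bar s^{\,a}(1-z)/(1-\omega^az)$, with mean $s^a$. In all other cases it is holomorphic in $|z|<|s|$, with mean $\bar s^{\,a'}$. Hence $I(s)-I(\bar s)=\delta_{aa'}(\bar s^{\,a}-s^a)$. Now $s^{-b}-\bar s^{-b}=2i|s|^{-b}\sin(\pi b/N)$, and replacing $b$ by $b+N$ multiplies the $b$-th term by $-|s|^{-N}$. Summing the geometric series gives the result.
\end{proof}

Write $R_{i+1}U_i^aR_{i+1}^{-1}=U_i^a\sum_{b=0}^{N-1}g_{ab}U_{i+1}^b$. Then $g_{0b}=\delta_{0b}$. By \eqref{ratio}, the sum equals $(\alpha/\gamma)^a\phi_a(\delta U_{i+1}/\gamma)$ with $s=x_py_p/x_qy_q$. Therefore
\begin{equation}\label{gab}
g_{ab}=\frac{\gamma^N}{\gamma^N-\delta^N}\Big(\frac\alpha\gamma\Big)^a\Big(\frac\delta\gamma\Big)^bh_{ab}(s)\qquad(0<a,b<N).
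\end{equation}
Let $g^{(l)}$ be this matrix of size $N-1$ for the gate $R_l(p_l,q)$, and let $D_l=\diag(U_l,\dots,U_l^{N-1})$. Put
\[
\Lambda=D_i\,g^{(i+1)}D_{i+1}\cdots g^{(i+n)}D_{i+n}.
\]
When $U_i^a$ is conjugated by $R_{i+n}\cdots R_{i+1}$, the part of degree $b\neq0$ in $U_{i+n}$ is the entry $\Lambda_{ab}$.

\begin{Prop}\label{decay}
We have $\|\Lambda\|\le Ce^{-cn}$.
\end{Prop}

\begin{proof}
First fix $\kappa>0$ and the $p_l\in\T$, and let $q$ vary in the doubly connected slit domain
\[
\mathbb A=\{\mu\in\C\mid \mu^N\notin[0,\kappa]\cup[\kappa^{-1},\infty)\}.
\]
On $\mathbb A$ the functions $x_q,y_q$ are holomorphic and non-zero. Since $s=1$ when $\lambda_{p_l}\lambda_q=1$, each $g^{(l)}$ is holomorphic on $\mathbb A$. It vanishes at $q=p_l$, because $R_l(p_l,p_l)=1$.

On the sides of the slits, $\lambda_q>0$ and $\arg s=\pm\pi/N$. Suppose that $\arg s=-\pi/N$. Then
\[
1+|s|^{-N}=\frac{\kappa\,|1-\lambda_p\lambda_q|^2}{\lambda_q\,|y_p|^{2N}} .
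\]
Consider the positive matrices
\[
G_1=\diag\Big(\Big|\frac{y_q}{x_q}\Big|^b\sin\frac{\pi b}N\Big),\qquad
G_0=\frac{\lambda_q}{\kappa}\diag\Big(\Big|\frac{y_q}{\mu_q^2x_q}\Big|^b\sin\frac{\pi b}N\Big),
\]
which do not depend on the $p_l$. By \eqref{gab} and Lemma \ref{orth}, we have $g^{(l)}G_l\,g^{(l)*}=G_{l-1}$, with the indices of $G$ read modulo $2$. The $D_l$ are unitary and commute with $G_0,G_1$. Hence $\Lambda G_{i+n}\Lambda^*=G_i$, and $\|\Lambda\|^2\le\|G_i\|\,\|G_{i+n}^{-1}\|$.

For $q\in\T$, unitarity of the gates gives $\Lambda_{ab}^*=\Lambda_{N-a,N-b}$. So $\Lambda_{ab}(q)^*=\Lambda_{N-a,N-b}(1/\bar q)$ on $\mathbb A$. This transfers the bound to the sides with $\arg s=\pi/N$.

Thus $\|\Lambda\|\le B(q)$ on the slits, where $B$ is independent of $n$ and of the $p_l$. Both $B$ and $\Lambda$ are continuous on each side, and have at most power singularities at the finitely many points with $\lambda_q\in\{0,\kappa,\kappa^{-1},\infty\}$. Let $\mathcal G>0$ be the Green function of $\mathbb A$. The function $\log\|\Lambda(q)\|+\sum_l\mathcal G(q,p_l)$ is subharmonic. By the Phragm\'en--Lindel\"of principle it is at most the Poisson integral of $\log B$, which is bounded on $\T$. Since $\mathcal G$ has a positive lower bound on $\T\times\T$, the estimate follows for this $\kappa$.

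Let $\epsilon_n(\kappa)$ be the maximum of $\|\Lambda\|$ over $i$ and all rapidities in $\T$. It is continuous in $\kappa$ and submultiplicative in $n$. It tends to $0$ for each $\kappa>0$, and $\epsilon_2(0)=0$ by \eqref{zero}. So every $\kappa$ has a neighborhood on which some $\epsilon_n$ is less than $1/2$. Compactness of $[0,\kappa_0]$ gives uniform constants.
\end{proof}

\subsection{Inhomogeneous transfer matrices}
Attach rapidities $p_{2j},p_{2j+1}$ to the site $j$, and let $V_0$ be an auxiliary copy of $V$. As in \cite{BPA88,BS90}, let $\mathcal R_j(q)$ be the operator
\[
\mathsf P\,R_1(p_{2j+1},q)R_0(p_{2j},q)R_2(p_{2j+1},q)R_1(p_{2j},q)\in\operatorname{End}(V\otimes V)
\]
acting on $V_0\otimes V_j$, where $\mathsf P$ is the flip. Set
\[
\Mo_n=\mathcal R_n(q)\cdots\mathcal R_1(q),\qquad T(q)=\tr_0\Mo_L .
\]
Up to a cyclic permutation of the factors, which sends the site $n$ to $0$, the operator $\Mo_n$ is the product of two staircases
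\begin{equation}\label{stairs}
(R_{2n-1}\cdots R_0)(R_{2n}\cdots R_1).
\end{equation}
If all $p_i$ are equal, comparison of matrix entries shows that $T(q)$ is the shift of the ring times $\tm(q)^2$.

\begin{Prop}\label{transfer}
\begin{enumerate}
\item The operators $T(q)$, $T(q)^*$ $(q\in\T)$ all commute.
\item Exchanging $p_i$ and $p_{i+1}$ conjugates $T(q)$ by $R_i(p_{i+1},p_i)$.
\item For $A\in\operatorname{End}(V_0\otimes V_1)$, put $A^{(n)}=\frac1N\tr_0(\Mo_nA\Mo_n^{-1})$. Then $\Mo_nA\Mo_n^{-1}-A^{(n)}$ and $A^{(n+1)}-A^{(n)}$ have norm at most $Ce^{-cn}\|A\|$.
\item $\|T(q)T(q)^*-1\|\le Ce^{-cL}$.
\end{enumerate}
\end{Prop}

\begin{proof}
By \eqref{braid}, a gate passes through one staircase with its index lowered by one, at the cost of $\rho^{\pm1}$. For the two staircases \eqref{stairs} the scalars cancel. This proves (2). Applied to four gates, it gives
\[
\mathcal R\,\Mo_L(q')\Mo_L(q)=\Mo_L(q)\Mo_L(q')\,\mathcal R,
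\]
where the two operators $\Mo_L$ have different auxiliary spaces, on which $\mathcal R$ acts. Taking traces shows that $T(q)$ and $T(q')$ commute.

Next multiply by $\Mo_L(q)^{-1}$ on both sides and transpose in its auxiliary space. The same argument shows that $T(q)^*=\tr_0\Mo_L(q)^{-1}$ commutes with $T(q')$, provided that the partial transpose of $\mathcal R$ is invertible. Up to a flip, this transpose is a product of diagonal matrices with entries $\Wb_{qq'}$ and of convolutions by $W_{qq'}$. The former are generically invertible by \eqref{weights}, and the latter by \eqref{zero} and analyticity. So (1) follows by continuity.

For (3), let $\mathcal A_i$ be the algebra generated by $Z_0,U_0,\dots,U_i$. Thus $\mathcal A_{2j}$ consists of all operators on the sites $0,\dots,j$. An element $B\in\mathcal A_i$ can be written as $\sum_aB_aU_i^a$ with $B_a\in\mathcal A_{i-1}$. Averaging over conjugation by powers of $U_{i+1}$ gives $\|B_a\|\le\|B\|$. The $B_a$ commute with $R_l$ for $l>i$. By Proposition \ref{decay}, conjugation by $R_l\cdots R_{i+1}$ takes $B$ to within $Ce^{-c(l-i)}\|B\|$ of $\mathcal A_{l-1}$, and all later gates fix $\mathcal A_{l-1}$ pointwise.

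Hence the right factor of \eqref{stairs} takes $A$ to within $Ce^{-cn}\|A\|$ of $\mathcal A_n$, and the left factor takes it as close to $\mathcal A_{2n-2}$. After the cyclic permutation, $\mathcal A_{2n-2}$ acts trivially on $V_0$. This gives the first estimate. The second follows because $\mathcal R_{n+1}$ commutes with $A^{(n)}$.

Finally, $T=\frac1N\sum_YY\Mo_LY^{-1}$, where $Y$ runs over the operators $X_0^aZ_0^b$. So $TT^*=\frac1N\sum_Y\tr_0(Y\Mo_LY^{-1}\Mo_L^{-1})$. The term $Y=1$ equals $1$. The other $Y$ are traceless, and their terms are $O(e^{-cL})$ by (3).
\end{proof}

Part (4) is a quantitative form of the inversion relation; compare the functional relations of \cite{BBP90}.

\section{The deformed energy operator}\label{S3}

From now on $L$ is so large that $T(q)$ is invertible for all parameters.

\begin{defn}
The \emph{energy operator} is
\[
\En=-\frac1{4\pi i}\oint_{\T}T'(q)T(q)^{-1}\,dq .
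\]
\end{defn}

\begin{Lem}\label{integer}
The operator $\En$ is Hermitian, equals $A_0$ at $\kappa=0$, and has the spectrum of $A_0$ for all $\kappa\in[0,\kappa_0]$.
\end{Lem}

\begin{proof}
The $T(q)$ have a common orthonormal eigenbasis. On a basis vector, $\En$ acts by $-\frac12$ times the winding number of the eigenvalue. So $\En$ is Hermitian with spectrum in $\frac12\Z$. It is continuous in $\kappa$, and hence its spectrum is constant. At $\kappa=0$, \eqref{zero} shows that $T(q)$ is $q^{-2A_0}$ times an operator independent of $q$.
\end{proof}

\begin{defn}
Consider uniformly bounded operators $B_j$, given for all $L$, all sites $j$ and all rapidities. They are \emph{quasi-local} if, for each $n<L/2$, $B_j$ is within $Ce^{-cn}$ of an operator on the sites at distance at most $n$ from $j$. This operator must be a function of the rapidities at those sites, the same for all $j$ and $L$. Continuous dependence on further parameters in a compact set is allowed.
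\end{defn}

We use the Lieb--Robinson bound for exponentially decaying interactions in the following standard form. It says that the evolution of a local operator changes exponentially little when distant terms of the generator are discarded.

\begin{Thm}[{see \cite[Sections 3 and 4]{NSY19}}]\label{LR}
Let $K_j(s)$, $0\le s\le s_0$, be quasi-local and Hermitian. Let $i\partial_s\U=\sum_jK_j\,\U$ and $\U(0)=1$. If the $B_j$ are quasi-local, then so are the $\U^*B_j\U$.
\end{Thm}

The next proof adapts the quasi-adiabatic continuation of Hastings and Wen \cite{HW05} to an integer spectrum.

\begin{Prop}\label{flow}
There is a unitary $\U=\U(\kappa)$, continuous in $\kappa$, such that $\U(0)=1$ and $\En=\U A_0\U^*$. It commutes with $\prod_jX_j$, and $B_j\mapsto\U^*B_j\U$ preserves quasi-locality.
\end{Prop}

\begin{proof}
Put $A=\mathcal R_1^{-1}\partial_q\mathcal R_1$. The term of $T'T^{-1}$ in which $\mathcal R_1$ is differentiated is
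\begin{equation}\label{density}
\tr_0(\Mo_LA)\,T^{-1}=A^{(L)}+O(e^{-cL}),
\end{equation}
by Proposition \ref{transfer}. The other terms have the same form, by cyclicity of the trace. Hence $\En=\sum_j\En_j$ with quasi-local $\En_j$, which we may replace by their Hermitian parts.

The differences $A^{(n+1)}-A^{(n)}$ and the error in \eqref{density} have second $\kappa$-derivatives $O(n^2)$ and $O(L^2)$. By the inequality $\|f'\|\le C(\|f\|+\|f\|^{1/2}\|f''\|^{1/2})$ for supremum norms, their first derivatives are exponentially small. So the $\partial_\kappa\En_j$ are quasi-local. By Theorem \ref{LR}, so are
\[
K_j=\frac1{2\pi}\int_0^{2\pi}(s-\pi)\,e^{is\En}(\partial_\kappa\En_j)e^{-is\En}\,ds .
\]
Let $K=\sum K_j$. Between eigenspaces of $\En$ with eigenvalues $m\ne n$, the operator $K$ equals $\partial_\kappa\En/i(m-n)$. The diagonal blocks of $\partial_\kappa\En$ vanish, since the spectrum is constant. Thus $\partial_\kappa\En=i[\En,K]$, and the solution of $i\partial_\kappa\U=K\U$ has the required properties.
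\end{proof}

\begin{Rmk}\label{local}
Suppose that all $p_i$ equal $p$. Each $g^{(l)}$ vanishes at $q=p$, so the errors in Proposition \ref{transfer}(3) vanish there to an order growing linearly in $n$. By \eqref{density}, each derivative of $\log\tm(q)$ at $q=p$ is, for large $L$, the sum of the translates of a fixed local operator. This is a well-known fact (cf.\ \cite{Lus76}).
\end{Rmk}

The vectors $\Omega_a=\U|\mathbf a\rangle$ form an orthonormal basis of $\ker\En$. Let $\Pi$ be the projection onto this space.

\begin{Prop}\label{Zinv}
There is a continuous function $m_r(\kappa)$ with $m_r(0)=1$, independent of $p\in\T$, such that, when all $p_i$ equal $p$,
\begin{align*}
\langle\Omega_a,Z_j^r\Omega_b\rangle&=\delta_{ab}\,\omega^{ra}m_r+O(e^{-cL}),\\
\langle\Omega_a,Z_i^rZ_j^{-r}\Omega_a\rangle&=|m_r|^2+O(e^{-c\operatorname{dist}(i,j)}).
\end{align*}
\end{Prop}

\begin{proof}
The operators $\U^*Z_j^r\U$ are quasi-local, and the $|\mathbf a\rangle$ are product vectors permuted by $\prod X_j$. This gives both formulas with some $m_r(p)$.

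For inhomogeneous rapidities, consider $\frac1N\tr(\Pi Z_i^rZ_j^{-r})$, where $i$ and $j$ are opposite sites. All gates except $R_{2i}$ and $R_{2j}$ commute with $Z_i^rZ_j^{-r}$. By Proposition \ref{transfer}(2), the trace is symmetric in the rapidities of each of the two arcs between $i$ and $j$. On each arc, let about half of the rapidities be $p$ and the others $1$. For any $p',p''\in\{p,1\}$, we can order them so that they equal $p'$ within distance $L/10$ of $i$ and $p''$ within distance $L/10$ of $j$. The trace then tends to $m_r(p')\overline{m_r(p'')}$. These four numbers are therefore equal, and $|m_r(p)-m_r(1)|^2=0$.
\end{proof}

\section{Magnetization of the states of energy zero}\label{S4}

In this section all $p_i$ equal $1$, which is the superintegrable point, and $L\equiv1\pmod N$. The plan of characterizing the spin operator by its commutation relations is due to \cite{Bax09,ISTPG10}. We include a short complete argument.

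\subsection{Onsager modules}
Let $A_1=\sum_j[X_j]$, where $[\omega^n]=n$ for $0\le n<N$. Note that $A_0=\sum_j[U_{2j+1}]$. Differentiating \eqref{ratio} gives
\begin{equation}\label{ham}
\tm'(1)=-(A_0+\kappa A_1)/(1-\kappa).
\end{equation}
On the sector $\prod X_j=\omega^Q$ $(0\le Q<N)$, put $\mathsf a=A_0/N$ and $\mathsf b=(A_1-Q)/N$. Since $U_i$ commutes with $U_{i-1}U_{i+1}$, the operator $[U_i]$ changes $[U_{i-1}]+[U_{i+1}]$ by $0$ or $\pm N$. Hence
\begin{equation}\label{DG}
[\mathsf a,[\mathsf a,[\mathsf a,\mathsf b]]]=[\mathsf a,\mathsf b],\qquad[\mathsf b,[\mathsf b,[\mathsf b,\mathsf a]]]=[\mathsf b,\mathsf a].
\end{equation}

\begin{Thm}[\cite{Dav90,DR00}]\label{Ons}
Let Hermitian operators $\mathsf a,\mathsf b$ satisfy \eqref{DG} and act irreducibly on a finite dimensional space. Then this space is a tensor product of irreducible $\mathfrak{su}_2$-modules on which, up to additive constants, $\mathsf a=\sum_iJ_i^z$ and $\mathsf b=\sum_i(\cos\theta_i\,J_i^z+\sin\theta_i\,J_i^x)$ with $0<\theta_i<\pi$.
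\end{Thm}

In the sector $Q$, the kernel of $A_0$ is spanned by $\upsilon_Q=N^{-1/2}\sum_a\omega^{-Qa}|\mathbf a\rangle$. So the module $\mathcal O_Q$ generated by $\upsilon_Q$ under $\mathsf a,\mathsf b$ is irreducible. Define polynomials $P_Q$ by
\[
(1+t+\dots+t^{N-1})^L=\sum_{Q=0}^{N-1}t^QP_Q(t^N).
\]
They all have degree $m=(N-1)(L-1)/N$. In the eigenbasis of the $X_j$ for the sector $Q$, all coordinates of $\upsilon_Q$ are equal. Hence $\langle\upsilon_Q,z^{\mathsf b}\upsilon_Q\rangle=P_Q(z)/P_Q(1)$. By Theorem \ref{Ons} and $P_Q(0)\neq0$, this equals $\prod_i(1-c_i+c_iz)^{2j_i}$, where $c_i=\sin^2(\theta_i/2)$ and the $j_i$ are the spins. In particular all roots of $P_Q$ are negative.

\begin{Lem}\label{roots}
The polynomial $P_0P_1\cdots P_{N-1}$ has simple roots.
\end{Lem}

\begin{proof}
Fix $z<0$. For any $L\ge1$, define a sequence $s^L$ by $s^L_Q=P_Q(z)$ and $s^L_{n-N}=zs^L_n$. Then
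\[
s_n^{L+1}-s_{n-1}^{L+1}=(1-z)s_n^L .
\]
Say that $s$ \emph{oscillates} if $\pm(-1)^is_{n_i}\ge0$ for a fixed sign and some $n_1<n_2<n_3<n_4=n_1+N$. If $s^{L+1}$ oscillates, then choosing a suitable index in each interval $(n_i,n_{i+1}]$ shows that $s^L$ oscillates. But $s^1_n=z^{-\lfloor n/N\rfloor}$ does not. So no $s^L$ oscillates, and similarly none vanishes identically. Therefore $s^L$ has at most one zero among $N$ consecutive terms, and no two $P_Q$ have a common root.

Differentiating the generating function gives
\[
QP_Q(z)+NzP_Q'(z)=\frac L{1-z}\big(s^{L+1}_{Q-1}-Nzs^L_Q\big).
\]
A double root of $P_Q$ would thus give $s^{L+1}_{Q-1}=s^{L+1}_Q=0$, which is impossible.
\end{proof}

It follows that $\mathcal O_Q=(\C^2)^{\otimes m}$, with $\mathsf a=\sum e_i$ and $\mathsf b=\sum f_i$. Here $e_i$ and $f_i$ are the projections onto $(0,1)$ and $(\sqrt{c_i},\sqrt{1-c_i})$. The eigenvalues of $e_i+\kappa f_i$ are $(1+\kappa\pm d_i)/2$, where
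\[
d_i=d(c_i),\qquad d(c)=\sqrt{(1+\kappa)^2-4\kappa c}.
\]
Let $\Upsilon_Q$ be the tensor product of the lower unit eigenvectors.

By \eqref{ham}, $\En$ commutes with $A_0+\kappa A_1$. So $\C\,\U\upsilon_Q$, the kernel of $\En$ in the sector $Q$, is an eigenline of $A_0+\kappa A_1$, as is $\C\Upsilon_Q$. Both lines are real-analytic in $\kappa$. At $\kappa=0$ both belong to the eigenvalue $0$, which is simple in the sector. Hence they coincide for all $\kappa\le\kappa_0$. Proposition \ref{Zinv} now gives
\begin{equation}\label{limit}
|m_r|=\lim_{L\to\infty}S_L,\qquad S_L=|\langle\Upsilon_r,Z_1^{-r}\Upsilon_0\rangle| .
\end{equation}

\subsection{The spin matrix element}

\begin{Lem}\label{unique}
Let $c_1,\dots,c_{2m}$ be distinct. Let $\varphi(\tau_1,\dots,\tau_{2m})$ be a multi-affine polynomial of degree at most $m$. Suppose that it vanishes to order $m$ at $(0,\dots,0)$ and at $(1,\dots,1)$, and to order $m-1$ at $(c_1,\dots,c_{2m})$. Then $\varphi$ is a multiple of the determinant $\Delta(\tau)$ with rows
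\[
(1,c_i,\dots,c_i^{m-1},\ \tau_i,c_i\tau_i,\dots,c_i^{m-1}\tau_i).
\]
\end{Lem}

\begin{proof}
Column operations show that $\Delta$ has these properties, and $\Delta\ne0$. Any such $\varphi$ is homogeneous of degree $m$, say $\varphi=\sum_{|I|=m}\varphi_I\prod_{i\in I}\tau_i$. Euler's identities at the first two points give $\sum_i\partial_i\varphi=0$. Thus $\varphi$ is a highest weight vector of weight zero in $(\C^2)^{\otimes2m}$, and so it is $SL_2$-invariant. Therefore it vanishes to order $m-1$ at $\tau_i=1/(z-c_i)$, for every $z$.

Let $|K|=m-1$ and $i\in K$. Apply $\prod_{l\in K\setminus\{i\}}\partial_l$, evaluate at this point, and take the residue at $z=c_i$. We find that
\[
\sum_{j\notin K}\frac{\varphi_{K\cup\{j\}}}{z-c_j}
\]
vanishes at $z=c_i$. It also has a double zero at infinity, because $\sum\partial_i\varphi=0$. So it has $m+1$ zeros, and if one of its $m+1$ residues vanishes, then all do. Varying $K$, we see that one vanishing coefficient forces $\varphi=0$. Hence the space of solutions has dimension one.
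\end{proof}

\begin{Prop}\label{value}
We have $m_r=M_r$.
\end{Prop}

\begin{proof}
Index the factors of $\mathcal O_r$ and $\mathcal O_0$ by disjoint sets $I$ and $J$. For real vectors $v_i=(v_{i0},v_{i1})$, put
\[
\xi_i=\sqrt{1-c_i}\,v_{i0}-\sqrt{c_i}\,v_{i1},\qquad \tau_i=-\sqrt{c_i}\,v_{i1}/\xi_i .
\]
Then $\xi_i(1-\tau_i)$ and $\xi_i\tau_i$ are eigencoordinates for $e_i=0,1$, while $\xi_i$ and $\xi_i(\tau_i-c_i)$ are eigencoordinates for $f_i=0,1$. Let $v^\perp$ be $v$ rotated by a right angle. This rotation exchanges the eigenlines of $e_i$, and those of $f_i$. Write
\[
\Big\langle\bigotimes_{i\in I}v_i,\ Z_1^{-r}\bigotimes_{j\in J}v_j^\perp\Big\rangle=\varphi(\tau)\prod_{i\in I\cup J}\xi_i .
\]
The operator $Z_1^{-r}$ preserves $\mathsf a$ and changes $\mathsf b$ by $0$ or $-1$. Hence $\varphi$ is a combination of products $\prod_{i\in K}\tau_i\prod_{i\notin K}(1-\tau_i)$ with $|K|=m$. It is also a combination of products $\prod_{i\in K}(\tau_i-c_i)$ with $|K|\in\{m-1,m\}$. By Lemmas \ref{roots} and \ref{unique}, $\varphi$ is a multiple of $\Delta$, with a factor independent of $\kappa$.

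Take $v_i$ to be the unit eigenvector of $e_i+\kappa f_i$ with the lower eigenvalue $\varepsilon_i$ for $i\in I$, and with the upper one for $i\in J$. The eigenvalue equation gives $\tau_i=\varepsilon_i$ and $\kappa c_i=\varepsilon_i(1+\kappa-\varepsilon_i)$. Thus $\Delta$ becomes a Vandermonde determinant,
\[
\Delta=\pm\kappa^{-m(m-1)}\prod_{i<j}(\varepsilon_i-\varepsilon_j).
\]
Here $|\varepsilon_i-\varepsilon_j|$ is $2\kappa|c_i-c_j|/(d_i+d_j)$ if $i,j$ lie in the same set, and $(d_i+d_j)/2$ otherwise. From $\xi_i^{-2}=(1-\varepsilon_i)^2/(1-c_i)+\varepsilon_i^2/c_i$ we get
\[
\xi_i^2=\frac{1-c_i}{d_i}\,\frac{d_i+1+\kappa}{d_i+1-\kappa}\quad(i\in I),\qquad
\xi_j^2=\frac{c_j}{d_j}\,\frac{d_j+1-\kappa}{d_j+1+\kappa}\quad(j\in J).
\]
Define a bilinear form on formal sums of points by $B([c],[c'])=\log(d(c)+d(c'))$. Put $\mathfrak n=\sum_I[c_i]-\sum_J[c_j]$ and $\mathfrak e=[0]-[1]$. Since $S_L=1$ at $\kappa=0$, the formulas above combine to
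\[
\log S_L^2=B(\mathfrak n,\mathfrak e)-B(\mathfrak n,\mathfrak n).
\]

For $c\in\C\setminus[0,1]$, let $z=1-1/c$ and let $t$ be its principal $N$-th root. Then
\[
Nt^QP_Q(z)=(1-z)^L\sum_l\omega^{-lQ}(1-\omega^lt)^{-L},
\]
and the term $l=0$ dominates. Therefore, locally uniformly,
\[
\frac{\prod_I(c-c_i)}{\prod_J(c-c_j)}=\frac{P_r(z)}{P_0(z)}\longrightarrow\Big(\frac c{c-1}\Big)^{r/N}.
\]
The kernel of $B$ is holomorphic near $[0,1]^2$. By Cauchy's formula, $\mathfrak n$ may be replaced by $\frac rN\mathfrak e$ in the limit. Since $B(\mathfrak e,\mathfrak e)=\log(1-\kappa^2)$, \eqref{limit} gives $|m_r|=M_r$.

The antilinear map induced by $(\sigma_j)\mapsto(-\sigma_{2-j})$ commutes with $A_0,A_1,Z_1$ and fixes each $\upsilon_Q$. So it commutes with $\Pi$. Hence $Nm_r^N=\lim\tr\big((\Pi Z_1^r\Pi)^N\big)$ is real. As $m_r$ is continuous and non-zero with $m_r(0)=1$, it is positive.
\end{proof}

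\section{Order parameter of the chiral Potts model}\label{S5}

Fix $\kappa\in(0,1)$ and a physical pair $(p,q)$, and take $\kappa_0=\kappa$. The letter $q'$ denotes any rapidity such that $(p,q')$ is physical, and $\partial$ is the derivative in $u_{q'}$.

\subsection{Markov chains of rows}
The commuting positive matrices $\tm(q')$ have common positive right and left eigenvectors $\Psi,\Psi'$, with eigenvalue $t_0(q')$. The stochastic matrices
\[
P_{q'}(\sigma,\sigma')=\frac{\tm(q')(\sigma,\sigma')\Psi(\sigma')}{t_0(q')\Psi(\sigma)}
\]
commute and preserve the probability measure $\pi\propto\Psi\Psi'$. We write $P=P_q$, and take norms of functions in $L^2(\pi)$. By the eigenvalue equation, changing one spin changes $\Psi$, $\Psi'$ and $\pi$ by factors between $C^{-1}$ and $C$.

For a local function $F$ of a row, let $\bar F$ be the average of its $L$ translates. Define vectors in $\C^{N-1}$ by
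\[
\mathbf z_\ell(\sigma)=\Big(\frac1\ell\sum_{j=1}^\ell\omega^{r\sigma_j}\Big)_{0<r<N},\qquad \mathbf M_a=(\omega^{ra}M_r)_{0<r<N}.
\]

\begin{Lem}\label{var}
Let $K=\sum_jK_j$ be the sum of the translates of a fixed real local operator, and suppose that $K\Psi=E\Psi$. Put $\mathcal K=\Psi^{-1}(K-E)\Psi$. Then $\|\mathcal KP\|\le C\sqrt L$.
\end{Lem}

\begin{proof}
The functions $\zeta_j=(K_j\tm)(\sigma,\sigma')/\tm(\sigma,\sigma')$ are bounded. For fixed $\sigma'$, the vector $\tm(\cdot,\sigma')$ is a tensor product over the sites. So the ratio $(K_iK_j\tm)/\tm$, which is always bounded, equals $\zeta_i\zeta_j$ when $K_i$ and $K_j$ have disjoint supports. With $\zeta=\sum\zeta_j$, the equations $K\Psi=E\Psi$ and $K^2\Psi=E^2\Psi$ give
\[
\sum_{\sigma'}P(\sigma,\sigma')(\zeta-E)^2\le CL\qquad\text{for all }\sigma .
\]
The kernel of $\mathcal KP$ is $P\cdot(\zeta-E)$. By the Cauchy--Schwarz inequality, $|\mathcal KPf|^2\le CL\,P|f|^2$. Integrating against $\pi$ proves the claim.
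\end{proof}

Let $\mathcal D(g)=\sum\pi(\sigma)|g(\sigma')-g(\sigma)|^2$, summed over pairs differing at one site. For $K=\partial\tm|_{q'=p}$, the operator $\mathcal K$ is a Markov generator preserving $\pi$, and all changes of one spin have rates bounded below. So $\mathcal D(g)\le-C\langle g,\mathcal Kg\rangle$ for real $g$. By Lemma \ref{var},
\begin{equation}\label{smooth}
\mathcal D(Pf)\le C\sqrt L\,\|f\|^2 .
\end{equation}

Let $\nu$ be a translation invariant Gibbs measure. Decompose it into ergodic components $\tilde\nu$ for the shift along the rows. These are Gibbs measures, because shift invariant events agree almost surely with tail events \cite[Chapters 7 and 14]{Geo11}. Let $\tilde\nu_n$ be the law of $(\sigma^n_1,\dots,\sigma^n_L)$ under $\tilde\nu$, and put
\[
f_n=\sqrt{\tilde\nu_n/\pi},\qquad \mathbf m_n=\tilde\nu(\mathbf z_1(\sigma^n)).
\]
Then $\|f_n\|=1$. By the ergodic theorem, $\bar F$ concentrates at $\tilde\nu(F(\sigma^n))$ under $\tilde\nu_n$ as $L\to\infty$.

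\begin{Lem}\label{overlap}
For almost every $\tilde\nu$, there is $c_0>0$ such that $\langle f_0,Pf_1\rangle\ge c_0$ for infinitely many $L$.
\end{Lem}

\begin{proof}
Let $\tilde\nu_{n,n+1}$ be the joint law of two consecutive rows on $L$ sites. Let $s_n$ be its relative entropy with respect to $\tilde\nu_n(\sigma)P(\sigma,\sigma')$. Let $s_n'$ be its relative entropy with respect to $\tilde\nu_{n+1}(\sigma')P^*(\sigma',\sigma)$, where $P^*$ is the adjoint in $L^2(\pi)$. The geometric mean of these two measures has total mass $\langle f_n,Pf_{n+1}\rangle$. By Jensen's inequality,
\[
\langle f_0,Pf_1\rangle\ge e^{-(s_0+s_0')/2}.
\]

Consider the box with rows $0,\dots,M$ and $L$ columns. The sum of the entries of $\tm^M$ is at least $t_0^M$. So, by the Gibbs property, each configuration in the box has $\tilde\nu$-probability at most
\[
e^{C(M+L)}\pi(\sigma^0)\prod_{n<M}P(\sigma^n,\sigma^{n+1}).
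\]
The chain rule and convexity of relative entropy, applied in both directions, give $\sum_{n<M}(s_n+s_n')\le C(M+L)$. The average of $s_n+s_n'$ over the components does not depend on $n$. Letting $M\to\infty$, we see that it is at most $C$. By Fatou's lemma, $\liminf_L(s_0+s_0')<\infty$ for almost every component.
\end{proof}

When such a component has been chosen, $L$ runs through these values.

\subsection{The rapidity $o$}
If $p=o$, then $\tm(q')$ is the analytic continuation of the family studied in Section \ref{S2}. Near $o$, it is the principal square root of $T(o)^{-1}T$. So $\En$ and all $\tm(q')$ are diagonal in one orthonormal basis. We may thus take $\Psi'=\Psi$ and $\pi=\Psi^2$.

\begin{Lem}\label{low}
If $p=o$, then $\|\En\,\tm(q)\|/(L\,t_0(q))\to0$ as $L\to\infty$.
\end{Lem}

\begin{proof}
We first show that $\En\Psi=0$. Fix $L$, and let the modulus vary in $(0,\kappa_0]$, with $o$ varying accordingly. The eigenvalue of $\En$ on $\Psi$ is an integer depending continuously on the modulus, so it is constant. Since $d\log\mu/du>0$, the vector $\Psi$ is the top eigenvector of $\mu\,\partial_\mu\tm$ at $o$. By \eqref{zero}, this operator tends to $-A_0$ as the modulus tends to $0$, while $\En\to A_0$. Hence the constant is $0$.

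Suppose that the lemma fails. Since $\En\le NL$, there are $\epsilon>0$ and, for infinitely many $L$, an eigenvalue $t$ of energy $n_L\ge\epsilon L$ with $|t(q)|\ge\epsilon\,t_0(q)$. Apply Lemma \ref{var} to the real local operators $\partial^i\log\tm|_{q'=o}$ of Remark \ref{local}. It shows that each derivative of $\log(t/t_0)$ at $o$ is $O(\sqrt L)$.

All eigenvalues are holomorphic and bounded by $e^{CL}$ on a fixed annulus around $\T$. By Proposition \ref{transfer}(4), the function $t(\mu)\overline{t(1/\bar\mu)}-1$ is $O(e^{-cL})$ on $\T$. By the three circles theorem, it tends to $0$ uniformly on a smaller fixed annulus. There $\frac1L\log|t|$ is a uniformly bounded harmonic function, and so is $\frac1L\log|t_0|$.

Hence the functions $\frac1L\partial_\mu\log(t/t_0)$ form a normal family near $\T$. All their derivatives at $o$ tend to $0$, so they tend to $0$ uniformly on $\T$. But their integral over $\T$ is $-2\pi i\,n_L/L$, which is a contradiction.
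\end{proof}

\begin{Prop}\label{special}
If $p=o$, then $\mathbf m_0\in\{\mathbf M_a\mid a\in\Z_N\}$ for almost every $\tilde\nu$.
\end{Prop}

\begin{proof}
Put $\eta=\Psi\cdot Pf_1$ and $G=\min_a|\mathbf z_\ell-\mathbf M_a|^2$. In $V^{\otimes L}$ we have $\|\eta\|\le1$. By Lemma \ref{low},
\[
\langle\U^*\eta,A_0\U^*\eta\rangle/L=\langle\eta,\En\eta\rangle/L\to0 .
\]
Propositions \ref{Zinv} and \ref{value} give $\limsup_L\langle\Omega_a,G\Omega_a\rangle\le C/\ell$, with $C$ independent of $\ell$.

Let $G_j$ be the translates of $G$. To any prescribed accuracy, we can approximate $\U^*G_j\U$ by an operator $B_j$ on an interval of fixed length. Let $\Pi_j$ project onto the configurations which are constant on this interval together with one adjacent site. Then $\Pi_jB_j\Pi_j$ is diagonal, with non-zero entries among the $\langle\mathbf a|B_j|\mathbf a\rangle$. Also $\sum_j(1-\Pi_j)$ is bounded by a fixed multiple of $A_0$. Hence the average over $j$ of $\|(1-\Pi_j)\U^*\eta\|^2$ tends to $0$, and
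\[
\limsup_L\langle\eta,\bar G\eta\rangle\le C/\ell .
\]

Suppose that $d=\min_a|\mathbf m_0-\mathbf M_a|>0$. For large $\ell$ we have $\tilde\nu(G(\sigma^0))>d^2/2$. So $\tilde\nu_0$ concentrates on $\{\bar G\ge d^2/2\}$. By Lemma \ref{overlap}, the restriction of $\eta$ to this set has norm at least $c_0$ in the limit. Thus $c_0^2d^2/2\le C/\ell$ for all large $\ell$, which is absurd.
\end{proof}

\subsection{Change of rapidity}
Consider the model $(p,q')$. For a site $v=(n,j)$, write
\[
b=\sigma^n_j,\quad a=\sigma^{n-1}_{j-1},\quad a'=\sigma^{n-1}_j,\quad c=\sigma^{n+1}_j,\quad c'=\sigma^{n+1}_{j+1}.
\]
Let $\psi=\partial\log W_{pq'}$ and $\bar\psi=\partial\log\Wb_{pq'}$. Let $\phi$ and $\bar\phi$ be the derivatives of $W_{q'q''}$ and $\Wb_{q'q''}$ in $u_{q''}$ at $q''=q'$. Define
\[
J_v=\psi(a-b)+\bar\psi(a'-b)-\bar\psi(b-c)-\psi(b-c')+\phi(a'-c')-\phi(a-c).
\]
The second part of the next lemma is proved by an argument of Mermin--Wagner type \cite{MW66}.

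\begin{Lem}\label{current}
In any Gibbs measure $\nu'$ of the model $(p,q')$, the function $J_v$ has mean zero given the spins other than $\sigma_v$. Moreover, $\sum_v\nu'(FJ_v)=0$ for every local function $F$.
\end{Lem}

\begin{proof}
Put $A(b)=W_{pq'}(a-b)\Wb_{pq'}(b-c)$ and $B(b)=\Wb_{pq'}(a'-b)W_{pq'}(b-c')$. Differentiating \eqref{STR} and its negated form gives
\begin{align*}
\sum_d\bar\phi(b-d)A(d)&=A(b)\big(\dot\rho+\phi(a-c)+\bar\psi(b-c)-\psi(a-b)\big),\\
\sum_d\bar\phi(d-b)B(d)&=B(b)\big(\dot\rho+\phi(a'-c')+\bar\psi(a'-b)-\psi(b-c')\big).
\end{align*}
Multiply these by $B(b)$ and $A(b)$ respectively, sum over $b$, and subtract. We get $\sum_bA(b)B(b)J_v=0$, which is the first claim.

It follows that $\nu'(FJ_v)=0$ for $v$ outside the support of $F$. Likewise $\nu'(J_vJ_w)=0$ unless $w$ equals or is adjacent to $v$. The sum of $J_w$ over a large box around $v$ telescopes to a function not involving $\sigma_v$. Hence $\sum_w\nu'(J_vJ_w)=0$. For finitely supported $\chi:\Z^2\to\mathbb R$, we obtain
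\[
\nu'\Big(\Big|\sum_v\chi(v)J_v\Big|^2\Big)=-\frac12\sum_{v,w}(\chi(v)-\chi(w))^2\,\nu'(J_vJ_w).
\]
The square lattice is recurrent, so the right side can be made arbitrarily small with $\chi=1$ on the support of $F$. The second claim now follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{Lem}\label{change}
Let $g=g_L\ge0$ satisfy $\|g\|=1$ and $\mathcal D(g)/L\to0$. Let $\mathbb P_{q'}$ be the law of the two-sided stationary chain $P_{q'}$, weighted by $g(\sigma^0)^2$ and averaged over rotations of the ring. Then every local limit point of $\mathbb P_{q'}$ is a Gibbs measure of the model $(p,q')$. For $n\ge1$ and every local function $F$ of a row,
\[
\mathbb E_{q'}F(\sigma^n)-\mathbb E_{q'}F(\sigma^0)\to0\qquad(L\to\infty).
\]
\end{Lem}

\begin{proof}
Away from the row $0$, the one-site conditional distributions are those of the model. Let $\Phi$ be a local function whose conditional mean at a site of the row $0$ vanishes in the model. In computing $\mathbb E_{q'}\Phi$, we may subtract from $g^2$ its value with that spin set to $0$. The Cauchy--Schwarz inequality and the average over rotations give $|\mathbb E_{q'}\Phi|\le C\sqrt{\mathcal D(g)/L}$. So the limit points have the correct one-site conditional distributions. As the weights are positive, they are Gibbs measures.

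Put $s=\partial\log P_{q'}$, and note that $\sum_{\sigma'}P_{q'}(\sigma,\sigma')s(\sigma,\sigma')=0$. By commutativity, $\partial(P_{q'}^n)=nP_{q'}^{n-1}\partial P_{q'}$. Therefore
\begin{align*}
\partial\,\mathbb E_{q'}F(\sigma^n)&=n\,\mathbb E_{q'}\big[F(\sigma^n)\big(s(\sigma^{n-1},\sigma^n)-s(\sigma^n,\sigma^{n+1})\big)\big]\\
&=n\sum_j\mathbb E_{q'}\big[F(\sigma^n)J_{(n,j)}\big].
\end{align*}
Only the sites in the support of $F$ contribute. So the derivative is bounded, locally uniformly in $q'$, and it tends to $0$ by Lemma \ref{current}. By dominated convergence, $\mathbb E_{q'}F(\sigma^n)-\mathbb E_{q''}F(\sigma^n)\to0$ whenever $(p,q'')$ is physical.

In one step of $P_{q''}$, a given spin changes with probability at most $C(u_{q''}-u_p)$. This is because $\Wb_{pq''}(l)=O(u_{q''}-u_p)$ for $l\ne0$, while the one-spin ratios of $\Psi$ are bounded. Letting $q''\to p$ finishes the proof.
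\end{proof}

We can now prove the main result.

\begin{Thm}\label{main}
Let $N\ge2$ and $0<\kappa<1$, and let $(p,q)$ be a physical pair. For every ergodic Gibbs measure $\nu$ of the chiral Potts model $(p,q)$, there is $a\in\Z_N$ such that
\[
\nu\big(\omega^{r\sigma_v}\big)=\omega^{ra}\,(1-\kappa^2)^{r(N-r)/2N^2}\qquad(0<r<N,\ v\in\Z^2).
\]
Every $a\in\Z_N$ occurs.
\end{Thm}

\begin{proof}
Take a component $\tilde\nu$ as in Lemma \ref{overlap}, and let $\epsilon>0$. Choose $\ell$ so that $F=|\mathbf z_\ell-\mathbf m_0|$ satisfies $\tilde\nu(F(\sigma^0))<\epsilon$. Put
\[
\chi=\max\big(0,\min(1,2-\bar F/\epsilon)\big),\qquad h=\chi\,Pf_1,\qquad g=h/\|h\| .
\]
Since $\|(1-\chi)f_0\|\to0$, we have $\liminf\|h\|\ge c_0$. Changing one spin changes $\chi$ by $O(1/L)$. So $\mathcal D(g)=O(\sqrt L)$ by \eqref{smooth}. As $\bar F\le2\epsilon$ on the support of $g$, Lemma \ref{change} gives
\begin{equation}\label{rows}
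\limsup_L\mathbb E_{q'}F(\sigma^n)\le2\epsilon\qquad\text{for all $q'$ and all }n\ge0.
\end{equation}

We first show that $\mathbf m_1=\mathbf m_0$. Let $A=\{\bar F\ge|\mathbf m_1-\mathbf m_0|-\epsilon\}$. By Jensen's inequality and the ergodic theorem, $\tilde\nu_1(A)\to1$. Moreover,
\[
\|h\|^2\le\langle h,Pf_1\rangle\le\|h\|\,\mathbb P_q(\sigma^1\in A)^{1/2}+\tilde\nu_1(A^c)^{1/2}.
\]
Thus $\liminf\mathbb P_q(\sigma^1\in A)\ge c_0^2$, and \eqref{rows} yields $c_0^2(|\mathbf m_1-\mathbf m_0|-\epsilon)\le2\epsilon$. Since $c_0$ does not depend on $\epsilon$, we get $\mathbf m_1=\mathbf m_0$. Hence $\lim_\ell\mathbf z_\ell(\sigma^0)$ is $\nu$-almost surely invariant under $\Z^2$. By ergodicity, $\mathbf m_0=\nu(\mathbf z_1)$ for almost every component.

If $p=o$, the formula now follows from Proposition \ref{special}. By \eqref{rot}, it holds for every physical pair in which one of the two rapidities has $u\equiv u_o\pmod{\pi/N}$.

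If $u_p\not\equiv u_o$, choose $q'$ with $(p,q')$ physical and $u_{q'}\equiv u_o$. Take a limit point of $\mathbb P_{q'}$, and then a limit point of its Ces\`aro averages over the rows $n\ge0$. By Lemma \ref{change} and \eqref{rows}, this is a translation invariant Gibbs measure of the model $(p,q')$ in which $F$ has mean at most $2\epsilon$. The same bound holds in one of its ergodic components. By the case just treated, the mean of $\mathbf z_\ell$ in that component is some $\mathbf M_a$. Hence $|\mathbf M_a-\mathbf m_0|\le2\epsilon$. Letting $\epsilon\to0$ proves the formula.

Finally, ergodic Gibbs measures exist by compactness and ergodic decomposition. Adding $1$ to all spins replaces $a$ by $a+1$.
\end{proof}

\begin{Rmk}
Let $\nu$ be any translation invariant Gibbs measure, for instance a limit of measures with periodic boundary conditions. By Theorem \ref{main} and the ergodic theorem, the average of $\omega^{r\sigma_v}$ over a large square has modulus tending to $M_r$, $\nu$-almost surely. We do not claim that there is only one ergodic Gibbs measure for each $a$, and we do not determine which values of $a$ a given boundary condition selects.
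\end{Rmk}

\end{document}
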